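\documentclass[10pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,mathtools,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmbis}{Theorem $\mathbf{1'}$}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}

\begin{document}
\title{Noncollapsing for the $\boldsymbol{H^{\alpha}}$-flow of mean convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that embedded, mean convex hypersurfaces in $\R^{n+1}$ which move by a power $\alpha>1$ of their mean curvature do not collapse. In particular, neither a double plane nor a grim reaper can arise as a blow-up. The estimate is local, holds in every dimension, and continues to hold through singularities. Its proof needs no monotonicity formula for the flow.
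\end{abstract}

\section{Introduction}

Let $\alpha>1$. We study closed domains $K_t\subset\R^{n+1}$ whose boundaries $M_t$ have positive mean curvature $H$ and move according to
\begin{equation}
\langle\dot X,\nu\rangle=H^{\alpha},\label{eq flow}
\end{equation}
where $\nu$ is the inner normal. Schulze investigated this flow for convex hypersurfaces in \cite{Schulze1,Schulze2}. In \cite{Schulze3} he continued it through singularities for compact mean convex domains and used it to prove isoperimetric inequalities. Maurer \cite{Maurer} showed that complete mean convex graphs evolve smoothly for all time.

For mean curvature flow, $\alpha=1$, the theory of mean convex singularities rests on noncollapsing: two sheets of $M_t$ cannot come close to each other relative to the scale on which they are curved. This is due to White \cite{White1,White2}. Sheng and Wang \cite{SW} and Andrews \cite{Andrews} proved it in the form of a lower bound for the inscribed radius, and Haslhofer and Kleiner \cite{HK} rebuilt the regularity theory on that bound. We prove noncollapsing for all $\alpha>1$.

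\begin{thm}\label{thm intro}
Let $\alpha>1$ and $n\ge1$. Let $K_t$ be the smooth or the weak $H^\alpha$-flow of a compact, smooth, strictly mean convex domain in $\R^{n+1}$. For every $t_*>0$ there are $\kappa,R>0$ such that the following holds for all $t\ge t_*$, $x\in K_t$ and $0<r\le R$.
\begin{enumerate}
\item Any two points of $B_{\kappa r}(x)\setminus K_t$ can be joined by a path in $B_r(x)\setminus K_t$.
\item The set $K_{t-r^{1+\alpha}}\cap B_r(x)$ contains a ball of radius $\kappa r$.
\item If $x\in\partial K_t$ and $K_t$ is a smooth domain with $|A|\le r^{-1}$ in $B_r(x)$, then $K_t$ contains a ball of radius $\kappa r$ that touches $\partial K_t$ at $x$.
\end{enumerate}
\end{thm}

Theorem $1'$ below is a local version, which also covers the complete graphs of \cite{Maurer}. The first assertion involves no curvature assumption. It is a higher dimensional relative of Huisken's chord-arc estimate for curves \cite{Huisken}. By the second assertion, no nonempty blow-up limit stays inside a slab.

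The known proofs do not extend to $\alpha>1$. White uses Huisken's monotonicity formula, for which no analogue is known. The two-point maximum principle of \cite{Andrews} was extended by Andrews, Langford and McCoy \cite{ALM}, but it bounds the inscribed radius only for concave speeds of homogeneity one. The speed $H^\alpha$ is convex, and the decisive term has the wrong sign. The equation also degenerates where $H$ vanishes, so that flat sides persist \cite{AMZ}. For homogeneity greater than one, control of the shape has mainly been obtained for convex hypersurfaces, see \cite{Schulze2,AM,LWZZ}. Embedded plane curves were treated very recently in \cite{G1,G2}. We know of no earlier noncollapsing theorem for \eqref{eq flow} that applies to general mean convex hypersurfaces of dimension $n\ge2$.

The proof has three steps. First, a monotone flow sweeps out a ball of radius $r$ only once. We deduce that, except for a set of times of measure $O(r^{1+\alpha})$, it resembles a stable minimal hypersurface in that ball. These measures are summable over dyadic radii. So at most times a fixed point sees minimal hypersurfaces on all small scales at once, and this replaces the monotonicity formula. We use it to show that a thin layer of $K_t$ which survives for a while has no holes, however small. Secondly, a layer of thickness $\delta$ loses thickness at a rate of order $\delta^\alpha\ll\delta$, so it was already thin long before. Thirdly, we blow up a layer that is almost the thinnest one. Its normalized thickness becomes a superharmonic function on a minimal hypersurface, and this function grows too fast to exist.

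We borrow several ideas. One-sided minimization and the plan of excluding holes before studying the gap between two sheets come from \cite{White1}; for \eqref{eq flow}, one-sided minimization is in \cite{Schulze3}. The passage from a gap to a superharmonic function also appears in the maximum principles of Simon \cite{Simon2} and Ilmanen \cite{Ilmanen}. The second step is a variant of Ilmanen's localized avoidance principle, see \cite{CCMS}. The regularity of the minimal limits is taken from Wickramasekera \cite{Wick}.

Section \ref{sec prelim} contains the basic estimates. Minimal limits are studied in Section \ref{sec stat} and thin layers in Section \ref{sec apriori}. The main theorem is proved in Section \ref{sec main}.

\section{Preliminaries}\label{sec prelim}

\subsection{Conventions}

The normal $\nu$ points into $K_t$, and $h_{ij}=\langle X_{ij},\nu\rangle$. Balls $B_r(x)$ are open, and $B_r=B_r(0)$. Convergence of closed sets is local Hausdorff convergence. Unless stated otherwise, constants depend only on $n$ and $\alpha$. When we rescale space by a factor $\lambda$, we rescale time by $\lambda^{1+\alpha}$.

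\subsection{Arrival times}

Let $D\subset\R^{n+1}$ be open and $T\in(0,\infty]$. A \emph{smooth flow in $D$} is a continuous function $u\colon D\to[0,\infty)$ which is smooth on $\{u<T\}$ and satisfies there
\begin{equation}
Du\neq0,\qquad-\divergence\frac{Du}{|Du|}=|Du|^{-1/\alpha}.\label{eq level}
\end{equation}
Times are taken in $(0,T)$, and we write
\[
K_t=\{u\ge t\},\qquad M_t=\{u=t\},\qquad U_t=\{u<t\}.
\]
Then $\nu=Du/|Du|$ and $H^\alpha=|Du|^{-1}$, so $M_t$ solves \eqref{eq flow}. Conversely, a smooth, properly embedded, strictly mean convex solution on a finite interval $[0,T)$ defines a smooth flow in the interior of $K_0$. Here $u$ is the arrival time, set equal to $T$ at points that are not reached. This includes the epigraphs of the solutions in \cite{Maurer}.

If $K_0$ is compact, smooth and strictly mean convex, Schulze \cite{Schulze3} constructs smooth functions $u^\varepsilon$ on $K_0$ with zero boundary values such that $u^\varepsilon(x)-\varepsilon z$ solves \eqref{eq level} in $K_0\times\R$. Along a sequence $\varepsilon\to0$ they converge uniformly to a function $u$. The sets $K_t=\{u\ge t\}$ form the \emph{weak flow}.

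Until Section \ref{sec main} all flows are smooth and $n\ge2$.

\subsection{Basic estimates}

We set
\[
\E_t(x,r)\coloneqq\int_0^r s^{-n}\int_{M_t\cap B_s(x)}H\,d\Hn\,ds.
\]

\begin{lem}\label{lem basic}
Let $u$ be a smooth flow in $D$ and $B_r(x)\Subset D$.
\begin{enumerate}
\item[(a)] If $G\Subset D$ is open and $\Hn(\partial G)<\infty$, then $\Hn(M_t\cap G)\le\Hn(\partial G\cap\overline{U_t})$. In particular, $\Hn(M_t\cap B_r(x))\le Cr^n$.
\item[(b)] If $W$ is a union of components of $U_t\cap B_r(x)$ and $x\in\overline W$, then $|W|\ge cr^{n+1}$.
\item[(c)] The functions $t\mapsto\E_t(x,r)$ and $t\mapsto r^{1-n}\int_{M_t\cap B_r(x)}H$ have $L^\alpha$-norm at most $Cr^{1+1/\alpha}$.
\item[(d)] If $x\in K_t$ and $\dist(x,M_t)\le r/2$, then $r^{-n}\Hn(M_t\cap B_r(x))\ge c-\E_t(x,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
The unit vector field $-\nu$ has divergence $H>0$. The divergence theorem on $G\cap U_t$ gives (a). Applied to $W\cap B_s(x)$, it shows that this set has perimeter at most $2v'(s)$ for almost every $s$, where $v(s)=|W\cap B_s(x)|>0$. The isoperimetric inequality yields $v'\ge cv^{n/(n+1)}$, and (b) follows.

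By the coarea formula, $\int\!\int_{M_t\cap B_s(x)}H^\alpha\,d\Hn\,dt\le|B_s|$. With (a) and H\"older's inequality, the $L^\alpha$-norm of $\int_{M_t\cap B_s(x)}H$ is therefore at most $Cs^{n+1/\alpha}$. This and Minkowski's inequality give (c).

The monotonicity formula for a fixed hypersurface \cite[\S17]{Simon} implies
\[
s^{-n}\Hn(M_t\cap B_s(x))\le r^{-n}\Hn(M_t\cap B_r(x))+\E_t(x,r)\qquad(0<s\le r).
\]
If $x\in M_t$, let $s\to0$. Otherwise take $s=2\dist(x,M_t)$. Then $K_t$ fills a definite fraction of $B_s(x)$, and so does $U_t$ by (b). The relative isoperimetric inequality bounds the left hand side from below. This proves (d).
\end{proof}

\begin{lem}\label{lem two}
Let $\phi$ be smooth. Suppose that $|X-Y|-\phi(X)$ has a local minimum on $\overline{U_s}\times\overline{U_s}$ at a pair $(X,Y)$ with $\ell\coloneqq|X-Y|>0$ and $|D\phi(X)|\le\frac12$. Put $e=(Y-X)/\ell$. Then $X,Y\in M_s$, $\nu(Y)=-e$, and $e+D\phi=\lambda\nu(X)$ with $\frac12\le\lambda\le\frac32$. Moreover,
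\begin{equation}
\lambda H(X)+H(Y)\le-\tr_{T_XM_s}D^2\phi+16\,|D\phi|^4/\ell.\label{eq two}
\end{equation}
\end{lem}

\begin{proof}
The gradients with respect to $X$ and $Y$ are $-(e+D\phi)$ and $e$. They do not vanish, which gives the first assertions. The angle $\vartheta$ between $e$ and $\nu(X)$ is acute, with $\sin\vartheta\le2|D\phi|$. Choose orthonormal bases $(v_i)$ of $T_XM_s$ and $(w_i)$ of $T_YM_s=e^\perp$ such that $v_i=w_i$ for $i<n$ and $v_n,w_n$ enclose the angle $\vartheta$. Moving $X$ and $Y$ along geodesics with these velocities, we obtain
\[
0\le|(w_i-v_i)^\perp|^2/\ell-D^2\phi(v_i,v_i)-\lambda\,h_X(v_i,v_i)-h_Y(w_i,w_i),
\]
where $\perp$ is the projection onto $e^\perp$. Sum over $i$ and use $|(w_n-v_n)^\perp|=1-\cos\vartheta\le\sin^2\vartheta$.
\end{proof}

\section{Stationary limits}\label{sec stat}

Besides Allard's compactness theorem \cite[\S42]{Simon}, we use three results on integral $n$-varifolds in open subsets of $\R^{n+1}$.
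\begin{enumerate}
\item[(V1)] (White \cite{White3}.) Suppose that boundaries $\partial K^j$ with locally bounded mass and first variation converge to $V$, and that $K^j\to E$ in $L^1_{\mathrm{loc}}$. Then the mod $2$ chain of $V$ is $\partial E$.
\item[(V2)] (Wickramasekera \cite{Wick}.) Let $V$ be stationary with stable regular part. Suppose that $V$ has no classical singularity, that is, no point near which $\spt V$ consists of three or more $C^{1,\beta}$ hypersurfaces meeting only along their common boundary. Then its singular set has dimension at most $n-7$. Under local mass bounds this class is compact, and the convergence is smooth near regular points of the limit.
\item[(V3)] (Ilmanen \cite{Ilmanen}.) If $V$ is stationary, its support is connected, and its singular set is $\mathcal H^{n-2}$-null, then its regular part is connected.
\end{enumerate}

Let $K^j$ be time slices of smooth flows whose domains exhaust $\R^{n+1}$. Denote their boundaries, exteriors and functions $\E$ by $M^j$, $U^j$ and $\E^j$. Consider the conditions
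\begin{gather}
\int_{M^j\cap B_R}H\to0\quad\text{for every }R,\label{eq slow1}\\
K^j\to S\quad\text{and}\quad\{y\in K^j:\E^j(y,1)\le\eta_j\}\to S\quad\text{for some }\eta_j\to0.\label{eq slow2}
\end{gather}
Let $\cS$ be the class of all closed sets $S$ that arise in this way. It is invariant under rigid motions and dilations. For $S\in\cS$, let $\rho_S(x)\in[0,\infty]$ be the supremum of all $r$ such that $\partial S\cap B_r(x)$ is smooth, possibly empty, with $|A|\le r^{-1}$. A regular point of $\partial S$ is a \emph{double point} if the complement of $S$ lies on both sides of it. A \emph{planar set} is a set $\{x:\langle x,e\rangle\in I\}$ with $|e|=1$, where $I$ is a closed interval that may be empty, a point, or unbounded.

\begin{lem}\label{lem structure}
Let $S\in\cS$, with $K^j$ as above.
\begin{enumerate}
\item[(a)] The sets $\overline{U^j}$ converge to $\overline{\R^{n+1}\setminus S}$. The $M^j$ converge to a varifold $V_S$ as in (V2) with support $\partial S$. Its multiplicity is two at double points and one at all other regular points.
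\item[(b)] The class $\cS$ is compact. The varifold $V_S$ and the set $\overline{\R^{n+1}\setminus S}$ depend continuously on $S$, and $\rho_S(x)$ depends continuously on $(S,x)$.
\item[(c)] If $\rho_S\equiv\infty$, then $S$ is planar and $V_S$ consists of at most two hyperplanes, counted with multiplicity.
\item[(d)] There is $\varepsilon_*>0$, independent of $S$, such that any component of $\partial S\cap B_1$ lying in a slab $\{|\langle x,e\rangle|\le\varepsilon_*\}$ is regular in $B_{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
At first we use only \eqref{eq slow1}. Along a subsequence, $M^j$ converges to a stationary integral varifold $V$, and the characteristic functions of $U^j$ converge in $L^1_{\mathrm{loc}}$. Their limit is the characteristic function of a union $Z$ of components of $\R^{n+1}\setminus\spt V$. By Lemma \ref{lem basic}(b), all limit points of $\overline{U^j}$ lie in $\overline Z$. Hence Lemma \ref{lem basic}(a) gives
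\begin{equation}
\|V\|(G)\le\Hn(\partial G\cap\overline Z)\label{eq osm}
\end{equation}
for every bounded open $G$ with $\Hn(\partial G)<\infty$.

Let $\Sigma$ be a component of the regular part of $V$. It has a constant multiplicity $m$, and $Z$ lies on a constant number $q\in\{0,1,2\}$ of its sides. If $q=2$, then $m$ is even by (V1). So $m\ge q$ in all cases. Let $\zeta\in C^\infty_c(\Sigma)$ and $\psi=(|\zeta|-a)_+$, where $a>0$ is a regular value of $|\zeta|$. We apply \eqref{eq osm} to the normal neighborhood $G=\{x+s\nu:|s|<\varepsilon\psi(x)\}$ and obtain
\[
m\,\Hn(\{\psi>0\})\le q\,\Hn(\{\psi>0\})+\frac{q\,\varepsilon^2}{2}\int_\Sigma\big(|\nabla\psi|^2-|A|^2\psi^2\big)+o(\varepsilon^2).
\]
Thus $m=q$. Letting $a\to0$ shows that $\Sigma$ is stable.

Suppose that $V$ has a classical singularity. By Hopf's boundary point lemma, the tangent cone there consists of at least three distinct half-hyperplanes with a common edge. By a diagonal argument this cone is again a limit of slices satisfying \eqref{eq slow1}, so the preceding statements apply to it. Since it is stationary, all angles between neighboring half-hyperplanes are less than $\pi$. Suppose that $k$ of the wedges between them belong to its set $Z$. Because $m=q$, the multiplicities add up to $2k$, and $k\ge1$. In the plane normal to the edge, take the polygon whose vertices are the unit vectors on the half-hyperplanes. Let $G$ be its product with an $(n-1)$-ball of radius $R$. As $R\to\infty$, \eqref{eq osm} bounds $2k$ by the total length of $k$ sides of the polygon. Each side is shorter than $2$, a contradiction. Hence (V2) applies to $V$. From $q\ge1$ we also get $\spt V=\partial Z$.

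Now we use \eqref{eq slow2}. Clearly $\R^{n+1}\setminus Z\subset S$. Suppose that $x\in S\cap Z$, and choose $y_j\in K^j$ with $y_j\to x$ and $\E^j(y_j,1)\to0$. The volume of $K^j$ near $x$ tends to zero, so $\dist(y_j,M^j)\to0$. By Lemma \ref{lem basic}(d), $x\in\spt V$, which is impossible. Thus $S=\R^{n+1}\setminus Z$. In particular $V$ is determined by $S$, and (a) holds.

A diagonal argument and (a) give the compactness and the first two continuity statements in (b). The function $\rho$ is lower semicontinuous by the smooth convergence in (V2). It is upper semicontinuous because minimal hypersurfaces with bounded curvature and area converge smoothly, and limit sheets that touch coincide.

If $\rho_S\equiv\infty$, then $\partial S$ consists of parallel hyperplanes. Apply \eqref{eq osm} to cylinders of fixed height and large radius whose faces are parallel to them. The total multiplicity between the faces is then at most the number of faces in $\overline Z$. Together with $m=q$ this proves (c).

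Finally, the restriction of $V_S$ to a component of $\partial S\cap B_1$ satisfies the hypotheses of (V2) in $B_1$, with a uniform mass bound. As $\varepsilon_*\to0$, such restrictions subconverge to a multiple of a flat disc. So (d) follows from (V2).
\end{proof}

We say that $K_t$ is \emph{$\varepsilon$-close to $S$ at $(y,r)$} if, within $B_{r/\varepsilon}(y)$, each of the two sets lies in the $\varepsilon r$-neighborhood of the other, and the same holds for their complements. A time $t$ is \emph{$\varepsilon$-quiet at $(y,r)$} if $t+r^{1+\alpha}/\varepsilon<T$ and there is one $S\in\cS$ such that $K_\tau$ is $\varepsilon$-close to $S$ at $(y,r)$ for all $\tau\in[t,t+r^{1+\alpha}/\varepsilon]$.

\begin{lem}\label{lem quiet}
For every $\varepsilon>0$ there is $\Lambda(\varepsilon)$ with the following property. If $u$ is a smooth flow in $D\supset B_{\Lambda r}(y)$, then the times that are not $\varepsilon$-quiet at $(y,r)$ lie in a set of measure at most $\Lambda r^{1+\alpha}$.
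\end{lem}

\begin{proof}
Let $y=0$ and $r=1$. For $j\in\mathbb N$, fix a finite cover of $B_j$ by closed balls of radius $1/j$ centered in $B_j$. In each of them choose a maximum point of $u$. Call $t$ \emph{$j$-admissible} if
\begin{itemize}
\item $\int_{M_t\cap B_j}H\le1/j$, and $\E_t(p,1)\le1/j$ at each chosen point $p$;
\item $[t,t+j]$ contains neither $T$ nor the maximum or minimum of $u$ on any ball of the cover.
\end{itemize}
If $B_{j+3}\subset D$, Lemma \ref{lem basic}(c) shows that the remaining times have measure at most some $C_j$, which does not depend on the flow.

If the assertion fails for $\Lambda=C_j+j+3$ and every $j$, we find flows and $j$-admissible times $t_j$ that are not $\varepsilon$-quiet. A subsequence of the slices $K_{t_j}$ converges to a set $S$. A ball of the cover meets $K_{t_j}$ only if its chosen point lies in $K_{t_j}$. Therefore \eqref{eq slow1} and \eqref{eq slow2} hold, and $S\in\cS$. For all $\tau\in[t_j,t_j+j]$ the sets $K_\tau$ meet the same balls of the cover, and so do the sets $U_\tau$. By Lemma \ref{lem structure}(a), $t_j$ is $\varepsilon$-quiet for large $j$, a contradiction.
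\end{proof}

A \emph{quiet sequence with limit $S$} consists of smooth flows whose domains exhaust $\R^{n+1}$ and of times $s_j$ that are $\varepsilon_j$-quiet at $(0,1)$, where $\varepsilon_j\to0$ and $K_{s_j}\to S$. We suppress the dependence of the flow on $j$. The limit belongs to $\cS$, and $\overline{U_{s_j}}\to\overline{\R^{n+1}\setminus S}$. By Lemma \ref{lem quiet}, after passing to a subsequence, such times can be found in any time intervals whose lengths tend to infinity.

\section{A priori estimates}\label{sec apriori}

\paragraph{Small gaps close slowly.}

The next lemma is where $\alpha>1$ is essential.

\begin{lem}\label{lem gap}
There is $c_0>0$ with the following property. Let $B_1\subset D$, and let $W^+$ and $W^-$ be different components of $U_t\cap B_1$. Let $x^\pm\in W^\pm\cap B_{1/8}$ and $\delta=|x^+-x^-|$. If $\theta\ge1$ and $\theta\,\delta^{\alpha-1}\le c_0$, then there are $y^\pm\in W^\pm$ with
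\[
|y^+|\le\tfrac14,\qquad|y^+-y^-|\le3\delta,\qquad u(y^\pm)\le t-\theta.
\]
In particular, $t\ge\theta$.
\end{lem}

\begin{proof}
If $c_0$ is small, so is $\delta$. Put $t'=\max u(x^\pm)<t$, $N=2\alpha/(\alpha-1)$ and $\eta(X)=1-64|X-x^+|^2$. The sets $W^\pm\cap\{u\le t'\}\cap\overline{B_{1/2}}$ are compact and disjoint. Among points $X$ of the first with $\eta(X)>0$ and points $Y$ of the second, we minimize
\[
\Psi(X,Y)=\log|X-Y|-N\log\eta(X)+\frac{\max\{u(X),u(Y),t-\theta\}-(t-\theta)}{\theta}.
\]
The minimum is attained and is at most $\Psi(x^+,x^-)\le\log\delta+1$. At a minimizing pair, $\ell=|X-Y|$ therefore equals $\mu\,\eta(X)^N$ for some $\mu\le3\delta$. In particular $|X|\le\frac14$ and $|Y|<\frac12$. It remains to show that $s\coloneqq\max\{u(X),u(Y)\}\le t-\theta$.

Suppose that $s>t-\theta$. Then Lemma \ref{lem two} applies with $\phi=\mu\,\eta^N$. Both mean curvatures in \eqref{eq two} are positive, so
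\[
H(X),\ H(Y)\le C\mu\,\eta^{N-2}+C\mu^3\eta^{3N-4}\le C\mu\,\eta^{N-2}.
\]
Now move $X$ and $Y$ backwards in time along the flow, with velocity $-H^\alpha\nu$. This variation is admissible, so it cannot decrease $\Psi$. Since $(N-2)\alpha=N$, we find
\[
\frac1\theta\le\frac{\lambda H(X)^\alpha+H(Y)^\alpha}{\ell}\le C\mu^{\alpha-1}\le C\delta^{\alpha-1}.
\]
This is false if $c_0$ is small. The last assertion follows from $u\ge0$.
\end{proof}

\begin{lem}\label{lem touch}
Consider smooth flows whose domains exhaust $\R^{n+1}$. Let $W_j^\pm$ be different components of $U_{t_j}\cap B_1$, and let $x_j^\pm\in W_j^\pm\cap B_{1/8}$ satisfy $|x_j^+-x_j^-|\to0$. Along a subsequence there are times $s_j<t_j$ forming a quiet sequence with a limit $S$, and points $y_j^\pm\in W_j^\pm\cap U_{s_j}$, such that
\[
|y_j^+-y_j^-|\le3|x_j^+-x_j^-|,\qquad y_j^\pm\to x_0\in\partial S\cap\overline{B_{1/4}}.
\]
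Let $\Sigma_0$ be the component of $\partial S\cap B_1$ through $x_0$. Then every regular point of $\Sigma_0$ is a double point, and is a limit of points of $W_j^+$ as well as of points of $W_j^-$.
\end{lem}

\begin{proof}
Lemma \ref{lem gap} with $\theta_j=c_0|x_j^+-x_j^-|^{1-\alpha}\to\infty$ gives the points $y_j^\pm$. We choose the times $s_j$ in $(t_j-\theta_j,t_j)$ and assume that $y_j^\pm\to x_0$.

A compact connected subset of $B_1\setminus S$ lies in $U_{s_j}\subset U_{t_j}$ for large $j$. Pass to a subsequence such that, for each component of $B_1\setminus S$, its compact subsets eventually lie in $W_j^+$, or in $W_j^-$, or in neither. Let $Z^+$ and $Z^-$ be the unions of the components of the first and second kind. By Lemma \ref{lem basic}(b), $|W_j^\pm\cap U_{s_j}\cap B_r(y_j^\pm)|\ge cr^{n+1}$ for $r\le\frac12$. Since $|U_{s_j}\cap S\cap B_1|\to0$, both $Z^+$ and $Z^-$ have positive measure in every ball around $x_0$.

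In each such ball their boundaries thus have positive $\Hn$-measure. So they contain regular points of $\partial S$, and $x_0\in\partial S$. The components of $\partial S\cap B_1$ are locally finite by the monotonicity formula and the area bound. Hence some regular point of $\Sigma_0$ is adjacent to $Z^+$, and some is adjacent to $Z^-$. The components of $B_1\setminus\partial S$ adjacent to a regular point depend on that point in a locally constant way, and $\reg\Sigma_0$ is connected by (V3). Therefore each of its points has $Z^+$ on one side and $Z^-$ on the other.
\end{proof}

\paragraph{Thin layers have no holes.}

We call $(x,t,r)$ a \emph{film} if $B_r(x)\subset D$ and there is a unit vector $e$ such that the two caps
\[
\{y\in B_r(x):\pm\langle y-x,e\rangle>\varepsilon_*r\}
\]
are contained in different components $W^\pm$ of $U_t\cap B_r(x)$. We call $W^\pm$ its \emph{sides}. Its \emph{thickness} is the distance between $W^+\cap B_{r/8}(x)$ and $W^-\cap B_{r/8}(x)$. Any other component has volume at most $C\varepsilon_*r^{n+1}$. We fix $\varepsilon_*\le\frac1{100}$ so small that, by Lemma \ref{lem basic}(b), only the two sides meet $B_{r/2}(x)$.

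\begin{lem}\label{lem film}
There is $c_1>0$ with the following property. Let $s_j$ be a quiet sequence with limit $S$, let $x$ be a double point of $S$, and let $0<r<c_1\rho_S(x)$. Then $(x,s_j,r)$ is a film for large $j$, and its thickness tends to zero.
\end{lem}

\begin{proof}
Write $d_\tau=\dist(\cdot,K_\tau)$. This function is nondecreasing in $\tau$.

\emph{Flatness.} Given $L$ and $\varepsilon_1$, call $K_\tau$ \emph{flat at $(y,a)$} if it is $\varepsilon_1$-close at $(y,a)$ to some $S'\in\cS$ with $\rho_{S'}(y)\ge La$. By Lemma \ref{lem structure}(b),(c), we can fix first $L$ large and then $\varepsilon_1$ small so that flatness at $(y,a)$ has two consequences.
\begin{enumerate}
\item[(F1)] There is a planar set $P$ with $|\min\{d_\tau,5a\}-\min\{\dist(\cdot,P),5a\}|\le a/100$ on $B_{20a}(y)$.
\item[(F2)] If $K_\tau$ is $\varepsilon_1$-close at $(y,a/2)$ to any member of $\cS$, then it is flat at $(y,a/2)$.
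\end{enumerate}
For (F2), note that as $\varepsilon_1\to0$ the two members of $\cS$ have the same limits, and $\rho$ is continuous. The components of the complement of $P$ are convex, and $\dist(\cdot,P)$ is affine or infinite on each. So (F1) implies the following for $p,q\in B_{20a}(y)$ with $d_\tau(p),d_\tau(q)\ge a$:
\begin{equation}
d_\tau\ge a/2\text{ on }[p,q]\quad\Longleftrightarrow\quad p\text{ and }q\text{ lie in the same component of }\R^{n+1}\setminus P.\label{eq side}
\end{equation}

Let $e$ be a unit normal of $\partial S$ at $x$. By Lemma \ref{lem structure}(b),(c), if $c_1$ is small, then $S\cap B_{20r}(x)$ is a single graph within distance $\varepsilon_*r/2$ of the tangent plane at $x$, and $\rho_S\ge Lr$ on $B_r(x)$. For large $j$ the sets $K_\tau$, $\tau\in I\coloneqq[s_j,s_j+1/\varepsilon_j]$, are as close to $S$ as we wish. In particular they are flat at $(y,r)$ for all $y\in B_r(x)$.

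Put $r_i=2^{-i}r$. Call $\tau\in I$ \emph{good for $y$} if $K_\tau$ is flat at $(y,r_i)$ for all $i\ge0$. By (F2) and Lemma \ref{lem quiet}, the times that are not good for a given $y\in B_r(x)$ lie in a set of measure at most $\Lambda(\varepsilon_1)\sum_ir_i^{1+\alpha}$. Since $|I|\to\infty$, for large $j$ any two points of $B_r(x)$ have a common good time. Fix such a $j$.

\emph{Chains.} Let $y\in U_{s_j}\cap B_r(x)$ and $\tau\in I$. A \emph{chain for $(y,\tau)$} is a sequence $(p_i)_{i\ge0}$ with $p_i=y$ for large $i$ and
\[
|p_i-y|\le3r_i,\qquad d_\tau(p_i)\ge r_i,\qquad d_\tau\ge r_{i+1}/2\ \text{ on }[p_{i+1},p_i].
\]
If $\tau$ is good for $y$, a chain exists. Set $p_i=y$ whenever $r_i\le d_\tau(y)$. Obtain each remaining $p_i$ by moving $p_{i+1}$ the distance $r_i$ straight away from the planar set that (F1) provides at $(y,r_{i+1})$, in any direction if that set is empty. This chain even satisfies $|p_i-y|\le2r_i$.

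Let $(p_i)$ and $(q_i)$ be two chains for $(y,\tau)$, with $\tau$ good for $y$. We claim that $d_\tau\ge r_i/2$ on $[p_i,q_i]$ for all $i$. This is clear for large $i$. If it holds for $i+1$, then \eqref{eq side} at $(y,r_{i+1})$ places $p_i,p_{i+1},q_{i+1},q_i$ in the same component of $\R^{n+1}\setminus P$. Since $d_\tau(p_i),d_\tau(q_i)\ge r_i$, the claim for $i$ follows from (F1).

\emph{Labels.} For $y\in U_{s_j}\cap B_r(x)$, take a chain at a good time and let $\sigma(y)$ be the sign of $\langle p_0-x,e\rangle$. A segment in $B_{4r}(x)$ on which $d_\tau\ge r/2$ cannot meet the tangent plane at $x$. By the claim, $\sigma(y)$ is therefore independent of the chain. It is also independent of the good time, because a chain at one time is a chain at all later times.

The function $\sigma$ is locally constant. Indeed, let $2r_k\le d_{s_j}(y)$, and let $y'\in B_r(x)$ with $|y'-y|\le r_k$. Choose a time that is good for both points, and take the chain for $y$ constructed above. Replacing $p_i$ by $y'$ for $i>k$ gives a chain for $y'$ with the same $p_0$.

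Finally, for $y=x\pm\frac r2e$, the points $p_0=x\pm2re$, $p_1=x\pm re$ and $p_i=y$ $(i\ge2)$ form a chain. So $\sigma(x\pm\frac r2e)=\pm1$, and the two caps lie in different components of $U_{s_j}\cap B_r(x)$. For each small $a>0$ the points $x\pm ae$ eventually belong to the two sides. Hence the thickness tends to zero.
\end{proof}

\paragraph{Lower bound on the thickness.}

\begin{lem}\label{lem thick}
For every $t_0>0$ there is $c_2=c_2(n,\alpha,t_0)>0$ with the following property. If $u$ is a smooth flow in $D\supset\overline{B_1}$, then every film $(x,t,r)$ with $B_r(x)\subset B_{1/2}$ and $t\le t_0$ has thickness at least $c_2r$.
\end{lem}

\begin{proof}
Put $p=(\alpha+1)/(\alpha-1)$. To a film of thickness $\delta$ with $B_r(x)\subset B_1$ and $t\le t_0$ we assign
\[
Q=\frac{\delta}{r\,(1-|x|)^p}.
\]
After rescaling, the last assertion of Lemma \ref{lem gap} with $\theta=1+t_0r^{-1-\alpha}$ shows that $\theta\,(\delta/r)^{\alpha-1}\ge c_0$. Hence
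\begin{equation}
Q\ge c(t_0)\Big(\frac{r}{1-|x|}\Big)^p.\label{eq Q}
\end{equation}
Up to any fixed time $t<T$, a smooth flow has interior touching balls of a uniform radius in $B_1$. So the radii of its films are bounded below, and the infimum of $Q$ up to that time is positive.

Suppose that the lemma is false. Then there are flows and films $(x_j,t_j,r_j)$ with $Q_j\to0$ such that no film of the same flow up to time $t_j$ has $Q<Q_j/2$. By \eqref{eq Q}, $r_j/(1-|x_j|)\to0$. We rescale so that $x_j=0$ and $r_j=1$, and rotate so that the vector $e$ of the film is fixed. The domains then exhaust $\R^{n+1}$, and the thickness $\delta_j$ tends to zero. By the choice of the films, for fixed $x$ and $r$ and large $j$,
\begin{equation}
\text{every film }(x,s,r)\text{ with }s\le t_j\text{ has thickness at least }\delta_j\,r/3.\label{eq minimal}
\end{equation}

Apply Lemma \ref{lem touch} to points of the two sides at distance at most $2\delta_j$. We obtain $s_j$, $S$, $y_j^\pm$, $x_0$ and $\Sigma_0$. No point of a cap is a limit of points of the opposite side. So $\Sigma_0$ lies in the slab $\{|\langle x,e\rangle|\le\varepsilon_*\}$, and $x_0$ is regular by Lemma \ref{lem structure}(d). Let $\Sigma$ be the component of $\partial S$ through $x_0$. By (V3), all of its regular points are double points.

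\emph{The normalized gap.} Let $x\in\reg\Sig\Sigma$ be given and choose $r<c_1\rho_S(x)$. By Lemma \ref{lem film}, $(x,s_j,r)$ is a film for large $j$. Let $\widetilde W_j^\pm$ be its sides. Near $x$, set $\ell_j=\dist(\cdot,\widetilde W_j^-)$ on the closure of $\widetilde W_j^+$ and $\ell_j=\infty$ elsewhere. Define
\[
g(x)\coloneqq\liminf_{j\to\infty,\ y\to x}\frac{\ell_j(y)}{\delta_j}\in[0,\infty].
\]
This value is unchanged if the two sides are interchanged. If one such film lies inside another, its sides are contained in those of the larger one. So $g$ does not depend on the choices, can be computed near $x$ from a single film, and is lower semicontinuous on $\reg\Sigma$. At nearby points off $\Sigma$ the same lower limit is infinite. The points $y_j^\pm$ lie on different sides of the film at $x_0$. This and \eqref{eq minimal} give
\begin{equation}
g(x_0)\le6,\qquad g\ge c_1\,\rho_S/3>0.\label{eq g}
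\end{equation}

\emph{The function $g$ is superharmonic.} Otherwise there are $x\in\reg\Sigma$ with $g(x)<\infty$ and a smooth $\varphi$ such that $g-\varphi$ has a strict local minimum at $x$ and $\Delta_\Sigma\varphi(x)>0$. With the nearest point projection $\pi$ onto $\Sigma$, put
\[
\tilde\varphi=\varphi\circ\pi+b\dist(\cdot,\Sigma)^2.
\]
If $b$ is large, $D^2\tilde\varphi(x)$ has positive trace on every hyperplane. For hyperplanes near $T_x\Sigma$ this follows from $\Delta_\Sigma\varphi>0$, and for all others from the second term. Along a subsequence, $\ell_j/\delta_j-\tilde\varphi$ has local minima $X_j\to x$ with $\ell_j(X_j)/\delta_j\to g(x)>0$. Let $Y_j$ be a nearest point to $X_j$ in the closure of $\widetilde W_j^-$. Lemma \ref{lem two} with $\phi=\delta_j\tilde\varphi$ gives, for some $c>0$ independent of $j$,
\[
0<\lambda H(X_j)+H(Y_j)\le-c\,\delta_j+O(\delta_j^3).
\]
This is impossible for large $j$.

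\emph{Conclusion.} The function $f=(7-g)_+$ is bounded and subharmonic on $\reg\Sigma$, and $f(x_0)\ge1$. The singular set is $\mathcal H^{n-2}$-null, so it has zero capacity, and $f$ is weakly subharmonic across it. By \eqref{eq g}, $f$ vanishes where $\rho_S>21/c_1$. The mean value inequality on stationary varifolds \cite[\S17]{Simon} yields, for all $R>0$,
\[
1\le\frac{C}{R^n}\int_{\Sigma\cap B_R(x_0)}f\le\frac{C}{R^n}\,\|V_S\|\big(B_R(x_0)\cap\{\rho_S\le21/c_1\}\big).
\]
Along a sequence $R\to\infty$, the sets $R^{-1}(S-x_0)$ converge to some $S_\infty\in\cS$. By Lemma \ref{lem structure}(b), the rescaled sets $\{\rho_S\le21/c_1\}$ accumulate only on the singular set of $\partial S_\infty$, which is closed and $\|V_{S_\infty}\|$-null. Hence the right hand side tends to zero, a contradiction.
\end{proof}

\section{Noncollapsing}\label{sec main}

\begin{thmbis}
Let $n\ge1$, $\alpha>1$ and $t_0>0$. There is $\kappa=\kappa(n,\alpha,t_0)>0$ with the following property. Let $K_t$ be a smooth flow in a domain containing $B_{2R}(x)$, or a weak flow with $B_{2R}(x)\subset K_0$. Then the following holds for all times $t\le t_0R^{1+\alpha}$ and all $0<r\le R$.
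\begin{enumerate}
\item Any two points of $B_{\kappa r}(x)\setminus K_t$ can be joined by a path in $B_r(x)\setminus K_t$.
\item If $x\in K_t$ and $t>r^{1+\alpha}$, then $K_{t-r^{1+\alpha}}\cap B_r(x)$ contains a ball of radius $\kappa r$.
\item If $x\in\partial K_t$ and $K_t$ is a smooth domain with $|A|\le r^{-1}$ in $B_r(x)$, then $K_t$ contains a ball of radius $\kappa r$ that touches $\partial K_t$ at $x$.
\end{enumerate}
\end{thmbis}

\begin{rem}
Rescale a flow at scales tending to zero, about bounded times and about points in a compact subset of the interior of $K_0$. If the limit is nonempty at time $t$, then by the second assertion it contains a ball of radius $\kappa\,(t-s)^{1/(1+\alpha)}$ at each time $s<t$. This excludes planes of multiplicity two, grim reaper cylinders, and all other ancient solutions confined to a slab.

Unlike the estimate of \cite{Andrews} for $\alpha=1$, the third assertion needs a curvature bound in a ball rather than at one point. We do not prove a pointwise bound $\kappa/H$ for the inscribed radius. The case $\alpha<1$, in which the proof of Lemma \ref{lem gap} breaks down, is left open.
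\end{rem}

\begin{proof}[Proof of Theorem $1'$]
We may assume that $x=0$ and $R=1$. First let the flow be smooth and $n\ge2$. Lemmas \ref{lem film} and \ref{lem thick} combine to the following statement.
\begin{itemize}
\item[$(*)$] Suppose that a quiet sequence arises from smooth flows in $B_2$, at times at most $t_0$, by rescaling about the origin at scales tending to zero. Then its limit has no double point.
\end{itemize}
Indeed, a double point would produce films whose ratio of thickness to radius tends to zero.

If the first assertion fails, there are flows, times $t_j\le t_0$, radii $r_j\le1$ and numbers $\kappa_j\to0$ such that two components of $U_{t_j}\cap B_{r_j}$ meet $B_{\kappa_jr_j}$. Rescale so that $\sqrt{\kappa_j}\,r_j$ becomes $1$. The domains then exhaust $\R^{n+1}$, and two components of $U_{t_j}\cap B_1$ come within $\sqrt{\kappa_j}$ of the origin. Lemma \ref{lem touch} produces a double point, contrary to $(*)$.

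If the second assertion fails with $\kappa_j\to0$, we rescale in the same way. The length of the interval $(t_j-r_j^{1+\alpha},t_j)$ then tends to infinity. We choose a quiet sequence in these intervals. Its limit $S$ contains the origin. In any bounded set, the radii of balls contained in $K_{s_j}$ tend to zero. So $\overline{U_{s_j}}\to\R^{n+1}$, and $S$ has empty interior. Thus $\partial S=S$ is nonempty, and all of its regular points are double points. This again contradicts $(*)$.

For $n=1$, both assertions follow by taking the product with a line. For a weak flow, we apply them in dimension $n+1$ to the smooth flows $v^\varepsilon=u^\varepsilon(y)-\varepsilon z+2\varepsilon$ in $B_2\subset\R^{n+2}$, which converge uniformly to $u(y)$. Given two points with $u<t$, choose $t'<t$ larger than both values. For small $\varepsilon$ both points lie in $\{v^\varepsilon<t'\}$, and every path in this set projects to a path in $\{u<t\}$. This proves the first assertion. The second follows by passing to the limit in the balls obtained for $v^\varepsilon$ and projecting.

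It remains to deduce the third assertion from the first. The component of $\partial K_t\cap B_{r/10}$ through the origin is a graph over its tangent plane and divides $B_{r/10}$ into two parts. The points outside $K_t$ close to the origin lie in one part. The open ball of radius $\kappa r/20$ tangent to $\partial K_t$ at the origin on the inner side lies in the other part, and within $B_{\kappa r/10}$. By the first assertion it contains no point outside $K_t$. We replace $\kappa$ by $\kappa/20$.
\end{proof}

Theorem \ref{thm intro} follows, because $K_{t_*}$ has positive distance from $\partial K_0$ and a compact flow exists only for a finite time.

\end{document}
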